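\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\M{\mathsf{M}}
\def\Par{\mathcal{P}}

\title[Cluster solutions for the liquid drop problem]{Cluster solutions of every genus and every volume for the liquid drop problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study bounded sets $\Omega\subset\R^3$ that satisfy
$$H(x)+\int_\Omega\frac{dy}{|x-y|}=\lambda,\qquad x\in\partial\Omega,$$
where $H$ is the mean curvature and $\lambda$ is a constant. These are the equilibria of Gamow's liquid drop model. For every $V>0$ and every integer $g\ge0$ we construct infinitely many equilibria of volume $V$ whose boundary is a connected embedded surface of genus $g$. They are clusters of small balls joined by thin necks. Without the Coulomb term such clusters are ruled out by Alexandrov's theorem.
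\end{abstract}

\maketitle

\section{Introduction and main results}

The liquid drop model of Gamow \cite{Ga} describes an atomic nucleus as a region $\Omega\subset\R^3$ with energy
$$|\partial\Omega|+\frac12\int_\Omega\int_\Omega\frac{dx\,dy}{|x-y|}.$$
The first term is surface tension and the second is the repulsion of the protons. Critical points at fixed volume, including the unstable ones, are at the basis of the Bohr--Wheeler theory of fission \cite{BW}. We refer to \cite{CMT} for a survey. A critical point solves
\begin{equation}\label{eq}
H+\phi_\Omega=\lambda\ \text{ on }\partial\Omega,\qquad |\Omega|=V,\qquad \phi_\Omega(x)=\int_\Omega\frac{dy}{|x-y|},
\end{equation}
for some $\lambda\in\R$. Here $H$ is the sum of the principal curvatures, so that $H=2$ on the unit sphere. By an \emph{equilibrium} we mean a bounded open set with smooth embedded boundary that solves \eqref{eq}.

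Balls are always equilibria. They minimize the energy for small $V$, while for large $V$ there is no minimizer, see \cite{KM,Ju,LO}. Few other equilibria are known. Frank \cite{Fr} obtained a branch bifurcating from the ball at $V=10$. For large $V$, Ren and Wei \cite{RW1,RW2} found tori of revolution and pairs of such tori. Again for large $V$, del Pino, Musso and Z\'u\~niga \cite{dPMZ} found tori close to a Delaunay unduloid bent along a circle. For small $V$, del Pino, Frank and Musso have announced equilibria made of two almost equal spheres and a thin neck. Rows of touching spheres appear at a formal level already in \cite{BW,CS}, and numerical branches are computed in \cite{XD}.

Each of these constructions works in a special range of volumes, and only produces surfaces of genus zero or one. To our knowledge two basic questions have remained open. Which closed surfaces bound an equilibrium? Are there infinitely many equilibria of a given volume?

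If the Coulomb term is dropped, the only connected solutions are balls \cite{Al}. One can join spheres by small necks, but in an embedded surface every neck pulls its two spheres together, and nothing resists this pull. Kapouleas overcame the obstruction by allowing self-intersections \cite{Ka1}, or by adding a centrifugal force \cite{Ka2}. Butscher and Mazzeo \cite{BM} used the curvature of an ambient manifold.

A similar obstruction occurs for the nonlinear Schr\"odinger equation, which has no clusters of bumps at a nondegenerate minimum of the potential \cite{KW}. Ruiz and Vaira \cite{RV} showed that a Poisson term creates clusters at certain degenerate minima. Although that term is a small perturbation for each bump, it makes the bumps repel like point charges, and this repulsion balances the attraction in the reduced problem. We apply their idea to \eqref{eq}, with spheres in place of bumps and with the necks as the source of attraction. It answers both questions for connected boundaries.

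\begin{theorem}\label{main}
For every $V>0$ and every integer $g\geq0$ there is a sequence of equilibria $\Omega_n$ of volume $V$ such that $\partial\Omega_n$ is connected of genus $g$ and $|\partial\Omega_n|\to\infty$.
\end{theorem}

The clusters are modelled on planar graphs. Given an integer $K$, a set $S\subset\{1,\dots,K-1\}$ and $b\in\{0,1\}$, the graph $\G=\G(K,S,b)$ has the following vertices:
\begin{itemize}
\item[(G1)] the \emph{chain} $A_k=(2k,0,0)$, $1\le k\le K$;
\item[(G2)] for each $s\in S$, two \emph{ears} $E_s^\pm=(2s+1,\pm\sqrt3,0)$;
\item[(G3)] if $b=1$, the \emph{head} $E_0^\pm=(2-\sqrt3,\pm1,0)$.
\end{itemize}
Two vertices are adjacent when their distance is $2$. For an integer $L\ge4$, we call $\G$ \emph{$L$-admissible} if $S\subset[L,K-L]$ and distinct elements of $S$ differ by at least $L$. In that case $E_s^\pm$ is adjacent only to $A_s$ and $A_{s+1}$, and the head forms a triangle with $A_1$. There are $N=K+2|S|+2b$ vertices, which we also denote by $Q_1,\dots,Q_N$, and $N-1+2|S|+b$ edges.

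\begin{theorem}\label{precise}
There exist $L$ and $K_0$ with the following property. If $K\ge K_0$, $\G(K,S,b)$ is $L$-admissible and $0<V\le\sqrt K$, then there is an equilibrium $\Omega$ of volume $V$ whose boundary is connected of genus $2|S|+b$. Moreover, set $\gamma=(2/\lambda)^3$. There are points $P_1,\dots,P_N$ such that, as $K\to\infty$, uniformly in $S$, $b$ and $V$:
\begin{enumerate}
\item $\gamma=\frac{3V}{4\pi N}(1+o(1))$ and $|\partial\Omega|=(36\pi NV^2)^{1/3}(1+o(1))$.
\item $|(P_i-P_j)-(Q_i-Q_j)|\le o(1)\,|Q_i-Q_j|$ for all $i,j$.
\item The sets $\gamma^{-1/3}\Omega$ and $\gamma^{-1/3}\partial\Omega$ are at Hausdorff distance $o(1)$ from $\bigcup_iB(P_i,1)$ and $\bigcup_i\partial B(P_i,1)$, respectively.
\end{enumerate}
\end{theorem}

Theorem \ref{main} follows by writing $g=2m+b$, taking $S=\{L,2L,\dots,mL\}$ and letting $K\to\infty$. The freedom in the choice of $S$ gives more.

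\begin{corollary}\label{count}
There is $c>0$ such that, for every $V>0$ and all sufficiently large $\mathcal A$, there are at least $\exp(c\,\mathcal A^3/V^2)$ pairwise non-congruent equilibria of volume $V$ with $|\partial\Omega|\le\mathcal A$.
\end{corollary}

The proof is a Lyapunov--Schmidt reduction, and several of its tools come from the theory of constant mean curvature surfaces. Balanced graphs of spheres, and the small dislocations used below, are due to Kapouleas \cite{Ka1}. The weights at the necks are of the kind used by Mazzeo and Pacard \cite{MP}. The flux through a neck is that of Korevaar, Kusner and Solomon \cite{KKS}. A balance between neck tension and Coulomb force also underlies \cite{dPMZ}. There the necks have a fixed size relative to the beads, which ties the number of beads to the volume.

In our construction the small parameter is $V/N$. Thus $V$ is arbitrary, but the dimension of the reduced problem tends to infinity, and the errors made on the individual spheres cannot be summed. For this reason we do not expand a reduced functional as in \cite{RV}. We use instead an exact identity for the force across each section of the chain, in which these errors cancel. The genus comes from the ears and the head, which are placed so that every neck is under positive tension. We make no claim about stability.

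Section \ref{prel} solves the model problem of point charges on $\G$ and collects some facts on necks. Section \ref{aux} sets up the reduction and treats the auxiliary equation. Section \ref{red} deals with the bifurcation equation and concludes the proofs.

\section{Preliminaries}\label{prel}

We work with the rescaled equation
\begin{equation}\label{scaled}
H+\gamma\phi_\Omega=2\quad\text{on }\partial\Omega.
\end{equation}
If $\Omega$ solves \eqref{scaled}, then $\gamma^{1/3}\Omega$ solves \eqref{eq} with $\lambda=2\gamma^{-1/3}$ and $V=\gamma|\Omega|$. A solution of class $C^{2,1/2}$ is smooth. Indeed $\nabla\phi_\Omega$ is the single layer potential of minus the outer normal. So if $\partial\Omega$ is $C^{k,1/2}$, then so is $\phi_\Omega|_{\partial\Omega}$, and Schauder theory improves the regularity of $\partial\Omega$.

Throughout, $C$ and $c$ are positive constants independent of $K$, $S$, $b$, $V$ and of the parameters introduced later. The symbol $o(1)$ refers to $K\to\infty$ and is uniform in the same data.

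\subsection*{Point charges on the graph}
Let $\G$ be $L$-admissible, and write $i\sim j$ for adjacent vertices. Non-adjacent vertices are at distance at least $2\sqrt3$, and two edges with a common vertex make an angle of at least $\pi/3$. A ball of radius $R\ge1$ contains at most $CR$ vertices, whence
\begin{equation}\label{tail}
\sum_{j:\,|Q_j-Q_i|\ge R}|Q_i-Q_j|^{-2}\le C/R,
\end{equation}
with $C$ independent of $L$. We put
$$n^0_{ij}=\frac{Q_j-Q_i}{2}\quad(i\sim j),\qquad F^0_{ij}=\frac{Q_i-Q_j}{|Q_i-Q_j|^3},\qquad F_i^0=\sum_{j\ne i}F^0_{ij}.$$

The graph is invariant under the reflections $x_2\mapsto-x_2$ and $x_3\mapsto-x_3$. A family of numbers or vectors, indexed by vertices or by pairs of vertices, is called \emph{symmetric} if it is equivariant under both reflections. Vertices and edges that are not contained in the $x_1$-axis are called \emph{lateral}.

For $1\le k\le K-1$ let $I_k=\{i:(Q_i)_1\le2k\}$. Given a symmetric family of vectors $\F=(\F_i)$, we denote by $\Pi\F$ the following list:
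\begin{itemize}
\item the vector $\F_i\in\R^2\times\{0\}$, for each lateral vertex with $(Q_i)_2>0$;
\item the number $\sum_{i\in I_k}(\F_i)_1$, for each $k=1,\dots,K-1$.
\end{itemize}
On the chain, symmetry forces $\F_i$ to be parallel to the $x_1$-axis. Taking differences of consecutive sums we therefore obtain
\begin{equation}\label{Pi}
\Pi\F=0\ \text{ and }\ \sum_i\F_i=0\quad\Longrightarrow\quad \F_i=0\ \text{ for all } i.
\end{equation}

For a symmetric family of numbers $\sigma_{ij}=\sigma_{ji}$ on the edges, define
$$\M\sigma=\Pi\Big(\sum_{j\sim i}\sigma_{ij}n^0_{ij}\Big)_i .$$
Let $\sigma_k$ be the value of $\sigma$ on $A_kA_{k+1}$. Let $\sigma_k'$ be its value on $A_kE_k^\pm$ if $k\in S$, and $\sigma'_k=0$ otherwise. The system $\M\sigma=y$ reads
\begin{equation}\label{M}
\sigma_{ij}n^0_{ij}+\sigma_{ij'}n^0_{ij'}=y_i,\qquad\qquad \sigma_k+\sigma_k'=y_k,
\end{equation}
where $j,j'$ are the two neighbours of the lateral vertex $i$. The vectors $n^0_{ij}$ and $n^0_{ij'}$ make an angle $\pi/3$. Hence the first equations determine $\sigma$ on the lateral edges, the second ones determine it on the chain, and $\M$ is invertible. The tensions that hold unit charges in place are
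$$t=-\M^{-1}\Pi F^0 .$$

\begin{lemma}\label{tension}
If $L$ is large enough, then $c\le t_{ij}\le C\log K$ on every edge, $t_{ij}\le C$ on lateral edges, and
\begin{equation}\label{cut}
\sum_{i\in I_k,\ j\notin I_k}|Q_i-Q_j|^{-2}\le C\,t_k\qquad(1\le k\le K-1).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $L$. The upper bound on lateral edges follows from \eqref{tail} and \eqref{M}.

\emph{Ears.} Let $(f_1,f_2,0)$ be the force $F_i^0$ at $E_s^+$. The two edges at this vertex have directions $(\mp\frac12,-\frac{\sqrt3}2,0)$, so their tensions are $f_2/\sqrt3\pm f_1$. Every vertex gives a nonnegative contribution to $f_2$, and $A_s,A_{s+1}$ together give $\sqrt3/4$. The vertices within distance $L$ of $E_s^+$ are symmetric about the plane $x_1=2s+1$, so $|f_1|\le C/L$ by \eqref{tail}. Both tensions are thus at least $\frac14-C/L$.

\emph{Head.} Let $(f_1,f_2,0)$ be the force at $E_0^+$. The edges towards $A_1$ and $E_0^-$ have directions $(\frac{\sqrt3}2,-\frac12,0)$ and $(0,-1,0)$. Their tensions are $-2f_1/\sqrt3$ and $f_2+f_1/\sqrt3$. All contributions to $-f_1$ are nonnegative and that of $A_1$ is $\sqrt3/8$, so the first tension is at least $\frac14$. To the second tension, $E_0^-$ contributes $\frac14$, the ears contribute $O(1/L)$, and $A_{m+1}$ contributes
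$$-\frac{2m}{\sqrt3}\big((2m+\sqrt3)^2+1\big)^{-3/2}.$$
This vanishes for $m=0$ and is at least $-(4\sqrt3\,m^2)^{-1}$ for $m\ge1$. The second tension is therefore at least
$$\frac14-\frac{\pi^2}{24\sqrt3}-\frac CL>0.012-\frac CL .$$

\emph{Chain.} By \eqref{M},
$$t_k+t_k'=q_k:=\sum_{i\in I_k,\ j\notin I_k}\frac{(Q_j-Q_i)_1}{|Q_j-Q_i|^3}.$$
In each term $(Q_j-Q_i)_1\ge1$ and $|(Q_j-Q_i)_2|\le2\sqrt3$. Hence $q_k$ is comparable to the sum in \eqref{cut}, which is at most $C\log K$ by \eqref{tail}. Let $m=\min(k,K-k)$. For each $l\le m$ there are $l$ pairs of chain vertices at distance $2l$ that are separated by $I_k$. Thus $q_k\ge\frac14\log(1+m)$. If $k\notin S$, then $t_k=q_k$. If $k\in S$, then $m\ge L$ and $0<t_k'\le C$, so that $q_k/2\le t_k\le q_k$ for large $L$.
\end{proof}

From now on $L$ is fixed as in Lemma \ref{tension}.

\subsection*{Necks}
We use cylindrical coordinates $(r,\theta,z)$. The graphs $z=\pm\zeta_0(r)$, with $\zeta_0=1-\sqrt{1-r^2}$, are caps of two tangent unit spheres. For small $\tau>0$ let $a=\tau+O(\tau^2)$ be the smaller root of $a(1-a)=\tau$, and define $\zeta_\tau$ on $[a,\frac15]$ by
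\begin{equation}\label{del}
\frac{\zeta_\tau'}{\sqrt{1+\zeta_\tau'^2}}=r+\frac\tau r,\qquad\zeta_\tau(a)=0.
\end{equation}
The graphs $z=\pm\zeta_\tau(r)$ form a smooth piece of a Delaunay unduloid with $H=2$. Its \emph{waist} is the circle $r=a$. After a dilation by $1/a$ it converges as $\tau\to0$, smoothly on compact sets, to the catenoid $r=\cosh z$. In particular $\zeta_\tau(2a)=O(a)$.

For $2a\le r\le\frac15$ the right-hand side of \eqref{del} is at most $\frac7{10}$. Therefore $|\zeta_\tau'-\zeta_0'|\le C\tau/r$ there, with corresponding bounds on higher derivatives. Integrating this estimate, and the inequality $\zeta_\tau'\ge r+\tau/r$, we get
\begin{equation}\label{neck}
\begin{gathered}
\|\zeta_\tau-\zeta_0\|_{C^0[a,1/5]}+\|\zeta_\tau-\zeta_0\|_{C^3[1/10,1/5]}\le C\tau|\log\tau|,\\
\zeta_\tau(r)\ge c(a+r^2)\quad\text{for } r\ge2a .
\end{gathered}
\end{equation}

We need the following classical nondegeneracy properties.

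\begin{lemma}\label{nondeg}
\begin{itemize}
\item[(a)] A harmonic function on $\R^2\setminus\{0\}$ with $|w|\le Cr^{3/2}$ is zero.
\item[(b)] Let $w$ be a Jacobi field on the catenoid $r=\cosh z$ with $|w|\le Cr^{3/2}$. If $w$ and $\partial_zw$ are orthogonal to $1,\cos\theta,\sin\theta$ on the waist, then $w=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Expand in Fourier series in $\theta$. In (a), the coefficients are combinations of $1,\log r$ or of $r^{k},r^{-k}$. No nonzero combination is $O(r^{3/2})$ both at $0$ and at $\infty$.

In (b), the $k$-th coefficient solves $w_k''-k^2w_k+2\cosh^{-2}(z)\,w_k=0$. For $|k|\le1$ its Cauchy data vanish. For $|k|\ge2$ it is a combination of $(k\mp\tanh z)e^{\pm kz}$, and a nonzero combination grows like $r^{|k|}$ at one end.
\end{proof}

\section{The Lyapunov--Schmidt reduction. The auxiliary equation}\label{aux}

Let $\G$ be $L$-admissible, $K$ large and $0<V\le\sqrt K$. We set
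$$v=\frac{4\pi}3,\qquad \e=\frac V{vN},\qquad\Lambda=|\log\e| .$$
Then $\e\le K^{-1/2}$ and $\log K\le2\Lambda$. The approximate solutions are indexed by the compact convex set
$$\Par=\Big\{(\gamma,\sigma,D):\ \frac\e2\le\gamma\le2\e,\quad \frac{t_{ij}}2\le\sigma_{ij}\le2t_{ij},\quad |D_{ij}|\le\e\Lambda^3\Big\}.$$
Here $\sigma$ is a symmetric family of numbers on the edges. The family $D$ is symmetric too, and consists of one vector $D_{ij}\in\R^3$ for each \emph{ordered} pair $i\sim j$. We define $\tau_{ij}$ by
\begin{equation}\label{tau}
2\pi\tau_{ij}=\gamma v^2\sigma_{ij},\qquad\text{so that}\qquad c\,\e\le\tau_{ij}\le C\e\Lambda .
\end{equation}

\emph{The centres.} We choose a symmetric family of points $P_i$, with $A_1$ kept in place, such that the points $O_{ij}=P_i+D_{ij}$ satisfy
$$|O_{ij}-O_{ji}|=2\qquad\text{for all } i\sim j.$$
On the chain, the $D_{ij}$ are parallel to the axis and the $P_i$ are found one after another. Each ear with $x_2>0$ is then a transversal intersection point of two circles in the plane $x_3=0$. The vertex $E_0^+$ is replaced by a transversal intersection point of a circle and a line. We take the intersection points that reduce to $Q_i$ when $D=0$.

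The $P_i$ depend smoothly on $D$, and each edge vector changes by $O(\e\Lambda^3)$. Adding along paths in $\G$ we find
\begin{equation}\label{centres}
|(P_i-P_j)-(Q_i-Q_j)|\le C\e\Lambda^3|Q_i-Q_j|\qquad\text{for all }i,j.
\end{equation}
The unit vectors $n_{ij}=\frac12(O_{ji}-O_{ij})=n_{ij}^0+o(1)$ lie in the plane $x_3=0$.

\emph{The surface.} Fix a smooth function $0\le\chi\le1$ with $\chi=1$ on $[0,\frac3{10}]$ and $\chi=0$ on $[\frac25,\infty)$. For $\omega\in\mathbb S^2$ put $\chi_{ij}(\omega)=\chi(|\omega-n_{ij}|)$. For fixed $i$ these functions have disjoint supports. The $i$-th \emph{bead} is the deformed sphere
\begin{equation}\label{bead}
\omega\longmapsto P_i+\omega+\sum_{j\sim i}\chi_{ij}(\omega)D_{ij}.
\end{equation}
Near $\omega=n_{ij}$ it coincides with $\partial B(O_{ij},1)$. So adjacent beads touch at one point, and the beads are otherwise disjoint.

At each contact point we take cylindrical coordinates with axis $n_{ij}$. We remove the two caps $z=\pm\zeta_0(r)$, $r\le\frac15$, and insert the \emph{neck}
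$$z=\pm\big(\chi(3r)\,\zeta_{\tau}(r)+(1-\chi(3r))\,\zeta_0(r)\big),\qquad a\le r\le\tfrac15,\quad\tau=\tau_{ij}.$$
This gives a smooth connected embedded surface $\Sigma$, invariant under the two reflections. It consists of $N$ spheres joined by $N-1+2|S|+b$ tubes, so its genus is $2|S|+b$. Let $\nu$ be its outer normal.

\emph{The norms.} Let $\rho=\min(r,\frac1{10})$ on the necks and $\rho=\frac1{10}$ elsewhere. For $x\in\Sigma$, let $U_x$ be the geodesic disc of centre $x$ and radius $c\rho(x)$, dilated by $1/\rho(x)$. By the description of the necks in Section \ref{prel}, for small $c$ the $U_x$ are graphs with uniformly bounded derivatives of every order. We denote by $X$ and $Y$ the spaces $C^{2,1/2}(\Sigma)$ and $C^{0,1/2}(\Sigma)$ with the norms
$$\|w\|_X=\sup_x\rho(x)^{-3/2}\|w\|_{C^{2,1/2}(U_x)},\qquad \|f\|_Y=\sup_x\rho(x)^{1/2}\|f\|_{C^{0,1/2}(U_x)} .$$
For $w\in X$ let $\Sigma_w$ be the image of $x\mapsto x+w(x)\nu(x)$.

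\begin{lemma}\label{geom}
If $\|w\|_X\le\e^{1/2}$, then $\Sigma_w$ is embedded and bounds a domain $\Omega_w$. For all $x\in\R^3$ and $R>0$,
\begin{equation}\label{growth}
|\Sigma_w\cap B(x,R)|\le C\min(R,R^2),\qquad|\Omega_w\cap B(x,R)|\le C\min(R,R^3).
\end{equation}
In each neck, the plane $z=0$ cuts $\Sigma_w$ transversally along one closed curve $\Gamma_{ij}$, which bounds a flat disc $\Delta_{ij}\subset\Omega_w$. These discs divide $\Omega_w$ into domains $\Omega_1,\dots,\Omega_N$. The boundary $\partial\Omega_i$ is at Hausdorff distance $o(1)$ from $\partial B(P_i,1)$, its area is $4\pi+o(1)$, and $|\Omega_i\triangle B(P_i,1)|=o(1)$.
\end{lemma}

\begin{proof}
On each $U_x$ the rescaled displacement $w/\rho(x)$ has $C^2$ norm at most $\e^{1/2}$. Away from the necks, $\Sigma_w$ is thus a small perturbation of pieces of spheres that stay at a fixed distance from each other. The part $r\le4a$ of a neck, dilated by $1/a$, is $C^2$-close to a fixed compact piece of the catenoid.

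The part $2a\le r\le\frac15$ consists of two graphs of bounded slope over the plane $z=0$, and they remain graphs after the perturbation. By \eqref{neck} and \eqref{tau}, their distance from that plane is at least
$$c(a+r^2)\ge c\,a^{1/4}r^{3/2}\ge c\,\e^{1/4}r^{3/2},$$
which is much larger than $|w|\le\e^{1/2}r^{3/2}$. So each of them stays on its own side of the plane.

This proves that $\Sigma_w$ is embedded, and also the claim on $\Gamma_{ij}$ and \eqref{growth} for $R\le1$. For $R\ge1$, a ball of radius $R$ meets at most $CR$ beads by \eqref{centres}. The properties of $\Omega_i$ follow from the first estimate in \eqref{neck}.
\end{proof}

Our goal is the next statement.

\begin{proposition}\label{goal}
For $K$ large there exist $(\gamma,\sigma,D)\in\Par$ and $w\in X$, with $\|w\|_X\le C\e\Lambda^2$, such that $\Omega_w$ solves \eqref{scaled} and $\gamma|\Omega_w|=V$.
\end{proposition}

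By \eqref{centres} and Lemma \ref{geom}, the set $\gamma^{1/3}\Omega_w$ then has all the properties listed in Theorem \ref{precise}.

We now introduce the obstructions. Let $\vartheta\ge0$ be a smooth even function of $\omega_3$, not identically zero, that vanishes for $|\omega_3|\le\frac12$. On the $i$-th bead define the $\R^3$-valued functions
$$Z_i=\vartheta\,\omega,\qquad W_{ij}=(\Delta_{\mathbb S^2}+2)(\chi_{ij}\,\omega).$$
Their supports are disjoint from each other and from the necks, and we extend them by zero to $\Sigma$. The matrix $\int_{\mathbb S^2}\vartheta\,\omega\otimes\omega$ is positive definite.

Let $X_0$ be the space of those $w\in X$ such that:
\begin{itemize}
\item $\int_\Sigma wZ_i=0$ for every $i$;
\item on every waist, $w$ and its derivative along the meridians are orthogonal to $1,\cos\theta,\sin\theta$.
\end{itemize}
These are three conditions for each vertex and six for each edge.

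Let $H_w$ and $\phi_w$ be the mean curvature of $\Sigma_w$ and the potential $\phi_{\Omega_w}$, evaluated at $x+w(x)\nu(x)$ and regarded as functions of $x\in\Sigma$. We look for $w\in X_0$ and vectors $\alpha_i,\beta_{ij}\in\R^3$ such that
\begin{equation}\label{LS}
\left\{
\begin{array}{ll}
\text{a)}& H_w+\gamma\phi_w-2=\displaystyle\sum_i\alpha_i\cdot Z_i+\sum_{i\sim j}\beta_{ij}\cdot W_{ij},\\[5mm]
\text{b)}& \alpha=0,\quad\beta=0,\quad\gamma|\Omega_w|=V.
\end{array}\right.
\end{equation}
Sums over $i\sim j$ run over ordered pairs, and $|\alpha|$, $|\beta|$ denote maximum norms. We refer to a) as the auxiliary equation and to b) as the bifurcation equation. The rest of this section concerns a).

Let $J=\Delta_\Sigma+|\mathrm{II}|^2$ be the Jacobi operator of $\Sigma$. Define $f_0$ and $\mathcal N$ by
$$H_\Sigma=2-\sum_{i\sim j}D_{ij}\cdot W_{ij}+f_0,\qquad H_w=H_\Sigma-Jw+\mathcal N(w).$$

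\begin{proposition}\label{est}
If $\|w_0\|_X,\|w_1\|_X\le\e^{1/2}$, then
\begin{gather}
\|f_0\|_Y\le C\e\Lambda^2,\label{e1}\\
\|\mathcal N(w_1)-\mathcal N(w_0)\|_Y\le C\e^{1/2}\|w_1-w_0\|_X,\label{e2}\\
\|\phi_{w_0}\|_Y\le C\Lambda,\qquad\|\phi_{w_1}-\phi_{w_0}\|_Y\le C\Lambda\|w_1-w_0\|_X.\label{e3}
\end{gather}
\end{proposition}

\begin{proof}
If the unit sphere is displaced by a vector field $\xi$, its mean curvature changes by $-(\Delta_{\mathbb S^2}+2)(\xi\cdot\omega)$ to first order. By \eqref{bead}, $f_0=O(\e^2\Lambda^6)$ in $C^1$ outside the necks. In a neck, $f_0=0$ for $r\le\frac1{10}$. In the rest of the neck, $f_0=O(\tau|\log\tau|)=O(\e\Lambda^2)$ in $C^1$, by \eqref{neck} and \eqref{tau}. This gives \eqref{e1}.

On $U_x$ the displacement $w/\rho(x)$ has $C^{2,1/2}$ norm at most $\rho(x)^{1/2}\|w\|_X$. The mean curvature of a normal graph over $U_x$ is a smooth function of the $2$-jet of the displacement, with uniform bounds. Undoing the dilation multiplies it by $1/\rho(x)$. Hence
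$$\|\mathcal N(w_1)-\mathcal N(w_0)\|_{C^{0,1/2}(U_x)}\le C(\|w_0\|_X+\|w_1\|_X)\|w_1-w_0\|_X,$$
which implies \eqref{e2}.

For \eqref{e3} we use the following fact. If $k$ is smooth on $\R^3\setminus\{0\}$ and homogeneous of degree $-m<0$, then
$$|k(x-y)-k(x'-y)|\le C|x-x'|^{1/2}\big(|x-y|^{-m-1/2}+|x'-y|^{-m-1/2}\big).$$
Integrate over dyadic shells, using \eqref{growth} and the bound $CK$ on the diameter of $\Omega_w$. For $\|w\|_X\le\e^{1/2}$ and any bounded density $\mu$ we obtain
\begin{equation}\label{pot}
\begin{gathered}
0\le\phi_{\Omega_w}\le C\Lambda,\qquad\|\nabla\phi_{\Omega_w}\|_{C^{0,1/2}(\R^3)}\le C,\\
\Big\|\int_{\Sigma_w}\frac{\mu(y)}{|\cdot-y|}\,d\mathcal H^2(y)\Big\|_{C^{0,1/2}(\R^3)}\le C\Lambda\|\mu\|_\infty .
\end{gathered}
\end{equation}
The first bound in \eqref{e3} follows.

Now put $\dot w=w_1-w_0$ and $w_s=w_0+s\dot w$, and let $\nu_s$ be the normal of $\Sigma_{w_s}$. Then
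\begin{align*}
\phi_{w_1}(x)-\phi_{w_0}(x)={}&\int_0^1\dot w\,\nu\cdot\nabla\phi_{\Omega_{w_1}}(x+w_s\nu)\,ds\\
&+\int_0^1\int_{\Sigma_{w_s}}\frac{(\dot w\,\nu\cdot\nu_s)(y)}{|x+w_0(x)\nu(x)-y|}\,d\mathcal H^2(y)\,ds .
\end{align*}
By \eqref{pot}, both terms have $Y$-norm at most $C\Lambda\|\dot w\|_X$.
\end{proof}

Next we invert the linear part, with a bound that does not depend on the number of beads.

\begin{proposition}\label{lin}
For $K$ large and every $f\in Y$ there is a unique triple $(w,\alpha,\beta)$, with $w\in X_0$, such that
\begin{equation}\label{linear}
Jw+\sum_i\alpha_i\cdot Z_i+\sum_{i\sim j}\beta_{ij}\cdot W_{ij}=f .
\end{equation}
Moreover $\|w\|_X+|\alpha|+|\beta|\le C\|f\|_Y$.
\end{proposition}

\begin{proof}
The operator $J:X\to Y$ is Fredholm of index zero. The number of scalar unknowns in $(\alpha,\beta)$ equals the number of conditions that define $X_0$. So \eqref{linear} has index zero, and it is enough to prove the estimate.

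Suppose that it fails. Then there is a sequence of problems with $K\to\infty$, $\|w\|_X+|\alpha|+|\beta|=1$ and $\|f\|_Y\to0$. We omit the index of the sequence and pass to subsequences freely.

\emph{Step 1: the beads.} Choose any bead $i$ in each problem. We may assume that the set of directions $n_{ij}^0$ is the same along the sequence. After a translation, this part of $\Sigma$ converges smoothly to $\mathbb S^2$ away from the points $n^0_{ij}$. The limits of $w,\alpha_i,\beta_{ij}$ solve \eqref{linear} on the punctured sphere, with $J=\Delta_{\mathbb S^2}+2$ and $f=0$. They also satisfy
$$\int_{\mathbb S^2}wZ_i=0,\qquad|w|\le C|\omega-n^0_{ij}|^{3/2}.$$

The function $u=w+\sum_j\chi_{ij}\,\beta_{ij}\cdot\omega$ is bounded and solves $(\Delta_{\mathbb S^2}+2)u=-\alpha_i\cdot Z_i$. Its singularities are therefore removable. Testing with $\omega$ gives $\alpha_i=0$, so $u$ is a linear function of $\omega$. Since $u=w$ on the support of $Z_i$, the orthogonality condition gives $u=0$. Hence $w=-\beta_{ij}\cdot\omega$ near $n^0_{ij}$. A nonzero linear function on $\mathbb S^2$ cannot vanish at a point together with its gradient. Thus $\beta_{ij}=0$ and $w=0$.

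The beads were chosen arbitrarily. We conclude that $|\alpha|+|\beta|\to0$, and that $w\to0$ uniformly on $\{\rho\ge\delta\}$ for every $\delta>0$.

\emph{Step 2: the necks.} Interior Schauder estimates on the discs $U_x$ give
$$\|w\|_X\le C\big(\sup\rho^{-3/2}|w|+\|f\|_Y+|\alpha|+|\beta|\big).$$
So there are points $\bar x$ with $|w(\bar x)|\ge c\rho(\bar x)^{3/2}$. By Step 1, $\rho(\bar x)\to0$, and $\bar x$ lies in a neck, of waist radius $a$.

Suppose that $\rho(\bar x)/a\to\infty$. Dilate by $1/\rho(\bar x)$ and divide $w$ by $\rho(\bar x)^{3/2}$. By \eqref{del}, the sheet containing $\bar x$ converges, up to translations, to a punctured plane. The limit of $w$ is a nonzero harmonic function bounded by $Cr^{3/2}$. This contradicts Lemma \ref{nondeg}(a).

Suppose instead that $\rho(\bar x)/a$ is bounded. Dilate by $1/a$ and divide $w$ by $a^{3/2}$. The limit is a nonzero Jacobi field on the catenoid, bounded by $Cr^{3/2}$. It satisfies the conditions on the waist because $w\in X_0$. This contradicts Lemma \ref{nondeg}(b).
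\end{proof}

\begin{proposition}\label{auxsol}
For $K$ large and every $(\gamma,\sigma,D)\in\Par$, equation \eqref{LS}\,a) has a unique solution $(w,\alpha,\beta)$ with $w\in X_0$ and $\|w\|_X\le\e^{1/2}$. It satisfies
\begin{equation}\label{size}
\|w\|_X+|\alpha|+|\beta+D|\le C\e\Lambda^2 .
\end{equation}
The surface $\Sigma_w$ and the families $\alpha,\beta$ are symmetric. They depend continuously on the parameters, the surface in the $C^2$ topology.
\end{proposition}

\begin{proof}
The auxiliary equation can be written as
$$Jw+\sum_i\alpha_i\cdot Z_i+\sum_{i\sim j}(\beta_{ij}+D_{ij})\cdot W_{ij}=f_0+\mathcal N(w)+\gamma\phi_w .$$
On the ball $\|w\|_X\le\e^{1/2}$, Proposition \ref{est} and $\mathcal N(0)=0$ show that the right-hand side has norm at most $C\e\Lambda^2$. Its Lipschitz constant is at most $C(\e^{1/2}+\e\Lambda)$. By Proposition \ref{lin} we obtain a contraction of this ball of $X_0$. This yields existence, uniqueness and \eqref{size}. The problem is invariant under the two reflections, so uniqueness implies symmetry.

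For continuity, fix $\G$ and $V$ and take a convergent sequence in $\Par$. The surfaces $\Sigma$ converge smoothly. By \eqref{size}, a subsequence of the solutions converges, with $w$ converging in $C^2$. The limit solves the limiting problem, and it lies in the ball of radius $\e^{1/2}$ because $\e\Lambda^2=o(\e^{1/2})$. Uniqueness identifies this limit.
\end{proof}

\section{The reduced problem}\label{red}

From now on $(w,\alpha,\beta)$ is the solution given by Proposition \ref{auxsol}, and $\phi=\phi_{\Omega_w}$. The estimate \eqref{size} already shows how to make $\beta$ vanish by adjusting $D$. To treat $\alpha$ we compute the forces that act on the domains $\Omega_i$ of Lemma \ref{geom}.

Let $\Sigma_i=\Sigma_w\cap\partial\Omega_i$. Denote by $\nu_w$ the outer normal of $\Sigma_w$, and by $\eta_{ij}$ the outer conormal of $\Sigma_i$ along $\Gamma_{ij}$. The pull of a neck and the Coulomb force between two beads are
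$$T_{ij}=\int_{\Gamma_{ij}}\eta_{ij}+n_{ij}\int_{\Delta_{ij}}(\gamma\phi-2),\qquad F_{ij}=\gamma\int_{\Omega_i}\int_{\Omega_j}\frac{x-y}{|x-y|^3}\,dy\,dx .$$
They satisfy the exact relations
\begin{equation}\label{action}
T_{ij}=-T_{ji},\qquad F_{ij}=-F_{ji}.
\end{equation}
The normalized total force on the $i$-th bead is
$$\F_i=\frac1{\gamma v^2}\Big(\sum_{j\sim i}T_{ij}+\sum_{j\ne i}F_{ij}\Big).$$
The family $\F$ is symmetric and continuous on $\Par$, and $\sum_i\F_i=0$ by \eqref{action}.

\begin{lemma}\label{flux}
For every $i$,
$$\int_{\Sigma_i}(H+\gamma\phi-2)\,\nu_w=-\gamma v^2\F_i .$$
\end{lemma}

\begin{proof}
The position vector satisfies $\Delta_{\Sigma_w}x=-H\nu_w$. Hence
$$\int_{\Sigma_i}H\nu_w=-\sum_{j\sim i}\int_{\Gamma_{ij}}\eta_{ij}.$$
The outer normal of $\Omega_i$ on $\Delta_{ij}$ is $n_{ij}$, so the divergence theorem gives
$$\int_{\Sigma_i}(\gamma\phi-2)\nu_w=\gamma\int_{\Omega_i}\nabla\phi-\sum_{j\sim i}n_{ij}\int_{\Delta_{ij}}(\gamma\phi-2).$$
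Finally $\gamma\int_{\Omega_i}\nabla\phi=-\sum_{j\neq i}F_{ij}$, because the integral over $\Omega_i\times\Omega_i$ vanishes by antisymmetry.
\end{proof}

\begin{lemma}\label{forces}
Uniformly in $i$, $j$ and on $\Par$,
$$\frac{T_{ij}}{\gamma v^2}=\sigma_{ij}\big(n^0_{ij}+o(1)\big),\qquad\Big|\frac{F_{ij}}{\gamma v^2}-F_{ij}^0\Big|\le\frac{o(1)}{|Q_i-Q_j|^2}.$$
\end{lemma}

\begin{proof}
After a dilation by $1/a$, the surface $\Sigma_w$ near $\Gamma_{ij}$ is $C^1$-close to the catenoid near its waist. So $\Gamma_{ij}$ has length $2\pi a(1+o(1))$, and $\eta_{ij}=n_{ij}+o(1)$. By \eqref{pot} the integral over $\Delta_{ij}$ is $O(a^2)$. Since $a=\tau_{ij}(1+o(1))$, the first formula follows from \eqref{tau}.

Suppose that $i$ and $j$ are not adjacent. The kernel in $F_{ij}$ is at most $C|Q_i-Q_j|^{-2}$ on $B(P_i,1.1)\times B(P_j,1.1)$. By Lemma \ref{geom}, replacing $\Omega_i$ and $\Omega_j$ with $B(P_i,1)$ and $B(P_j,1)$ changes $F_{ij}/\gamma$ by $o(1)|Q_i-Q_j|^{-2}$. By Newton's theorem the integral over the two balls equals $v^2(P_i-P_j)|P_i-P_j|^{-3}$. We conclude by \eqref{centres}.

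If $i\sim j$ we use the tangent balls $B(O_{ij},1)$ and $B(O_{ji},1)$ instead. The error in $F_{ij}/\gamma$ is $o(1)$, since $|x|^{-2}$ is locally integrable. The integral over these balls is $-v^2n_{ij}/4=v^2(F^0_{ij}+o(1))$.
\end{proof}

We can now compare the true forces with the model of Section \ref{prel}.

\begin{proposition}\label{expansion}
Uniformly on $\Par$ and on the edges,
$$\big(\sigma-\M^{-1}\Pi\F\big)_{ij}=t_{ij}\,(1+o(1)).$$
\end{proposition}

\begin{proof}
Define $y$ by
$$\Pi\F=\M\sigma+\Pi F^0+y=\M(\sigma-t)+y.$$
Then $\sigma-\M^{-1}\Pi\F=t-\M^{-1}y$.

At a lateral vertex $i$, both edges have $\sigma_{ij}\le C$ by Lemma \ref{tension}. Lemma \ref{forces} and \eqref{tail} give $y_i=o(1)$.

In the sum over $I_k$, all the interactions inside $I_k$ cancel exactly, by \eqref{action}:
$$\gamma v^2\sum_{i\in I_k}\F_i=\sum_{\substack{i\in I_k,\ j\notin I_k\\ i\sim j}}T_{ij}+\sum_{i\in I_k,\ j\notin I_k}F_{ij}.$$
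The same cancellation occurs in $\M\sigma+\Pi F^0$. The first sum on the right involves only the edge $A_kA_{k+1}$ and at most two lateral edges. Therefore, by Lemmas \ref{forces} and \ref{tension},
$$|y_k|\le o(1)\Big(\sigma_k+C+\sum_{i\in I_k,\ j\notin I_k}|Q_i-Q_j|^{-2}\Big)\le o(1)\,t_k .$$

Solving \eqref{M}, we find that $\M^{-1}y$ is $o(1)$ on the lateral edges and $o(1)t_k+o(1)$ on $A_kA_{k+1}$. Since $t_{ij}\ge c$ on all edges, the claim follows.
\end{proof}

\begin{proposition}\label{solve}
For $K$ large, the bifurcation equation \eqref{LS}\,b) holds at some point of $\Par$.
\end{proposition}

\begin{proof}
Consider the continuous map
$$\Psi(\gamma,\sigma,D)=\Big(\frac V{|\Omega_w|},\ \ \sigma-\M^{-1}\Pi\F,\ \ D+\beta\Big).$$
By Lemma \ref{geom}, $|\Omega_w|=vN(1+o(1))$, so the first component is $\e(1+o(1))$. The second is a symmetric family, equal to $t_{ij}(1+o(1))$ on each edge by Proposition \ref{expansion}. The third is symmetric, and by \eqref{size} it is bounded by $C\e\Lambda^2\le\e\Lambda^3$. Thus $\Psi$ maps $\Par$ into itself, and Brouwer's theorem provides a fixed point.

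At this point $\gamma|\Omega_w|=V$, $\beta=0$ and $\Pi\F=0$. By \eqref{Pi}, $\F_i=0$ for every $i$. Inserting the auxiliary equation in Lemma \ref{flux}, we get
$$\int_{\Sigma_i}(\alpha_i\cdot Z_i)\,\nu_w=0 .$$
The matrix of this linear system for $\alpha_i$ is $\int_{\mathbb S^2}\vartheta\,\omega\otimes\omega+o(1)$, which is invertible. Hence $\alpha=0$.
\end{proof}

This proves Proposition \ref{goal}, and with it Theorems \ref{precise} and \ref{main}.

\begin{proof}[Proof of Corollary \ref{count}]
Take $K=\lfloor\mathcal A^3/(300V^2)\rfloor$ and $b=0$. Let $S$ be any set of multiples of $L$ in $[L,K-L]$. There are at least $2^{K/L-2}$ such sets. For each of them $N\le2K$. If $\mathcal A$ is large, Theorem \ref{precise} applies and gives an equilibrium of volume $V$ and area at most $\mathcal A$, since $72\pi<300$.

Suppose that two of these equilibria are congruent. They have the same $\lambda$, hence the same $\gamma$, so their dilations by $\gamma^{-1/3}$ are congruent. In either dilated set, consider the points at distance at least $0.9$ from the boundary. By Theorem \ref{precise}(3), they include all the centres $P_i$ and lie in $\bigcup_iB(P_i,0.2)$. The congruence therefore induces a bijection between the two sets of centres, which changes distances by at most $0.4$.

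Adjacent centres are at distance $2+o(1)$, and all other pairs are at distance at least $2\sqrt3-o(1)$. So the bijection is an isomorphism of the two graphs. The ears are exactly the vertices of degree two that belong to a triangle, and removing them leaves the chain. Hence the graph determines $S$ up to the reversal $s\mapsto K-s$. We obtain at least $2^{K/L-3}$ congruence classes.
\end{proof}

\end{document}
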